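\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Mainthm}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hgf}{\mathcal{H}^{\mathrm{gf}}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\an}{\mathrm{an}}
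\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{The envelope conjecture for arbitrary classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the envelope conjecture of Boucksom and Jonsson: on a unibranch projective variety over a trivially valued algebraically closed field of any characteristic, every numerical class has the envelope property. We also show that plurisubharmonicity on such a variety can be tested after any surjective pullback. For nef classes, this descent theorem needs no hypothesis on the singularities.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that non-Archimedean plurisubharmonic (psh) functions are insensitive to unibranch singularities, in every numerical class. We work over an algebraically closed field $k$ of arbitrary characteristic, with the trivial valuation. A variety is \emph{unibranch} if its normalization map is bijective, so normal varieties are unibranch. Our main result is the following.

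\begin{Mainthm}[Theorems \ref{thm.Descent}, \ref{thm.Envelope} and Corollary \ref{cor.Pullback}]
Let $X$ be a unibranch projective variety and let $\theta\in N^1(X)_{\R}$ be any class.
\begin{enumerate}
\item[(a)] If $(\varphi_\alpha)$ is a non-empty family of $\theta$-psh functions on $X^{\an}$ that is bounded above, then the upper semicontinuous regularization of $\sup_\alpha\varphi_\alpha$ is $\theta$-psh.
\item[(b)] Let $p\colon Y\to X$ be a surjective morphism of projective varieties. A function $\varphi$ on $X^{\an}$ is $\theta$-psh if and only if $p^*\varphi$ is $p^*\theta$-psh.
\end{enumerate}
If $\theta$ is nef, then \textup{(b)} holds for every projective variety $X$.
\end{Mainthm}

Statement (a) is called the \emph{envelope property}. It was conjectured in this generality by S.~Boucksom and M.~Jonsson \cite[Conjecture 5.14]{BJ}. It is equivalent to compactness of the space of sup-normalized $\theta$-psh functions, and for ample classes it is the hypothesis under which the Monge--Amp\`ere equation is solved in \cite{BJ}. They proved it for smooth varieties in characteristic zero or in dimension at most two, first for nef classes \cite{BJ} and then for all classes \cite{BJadd}. The method goes back to \cite{BFJ} and uses multiplier ideals on resolved models. The versions with test ideals in \cite{GJKM,FGK} assume resolution of singularities. Statement (b) is a counterpart of theorems of Forn\ae ss--Narasimhan and Demailly on complex spaces \cite{FN,Dem}.

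For a class that is not nef, psh functions have poles, and one has to control these as well. We do so by approximating an envelope from above by a single linear system.

\begin{theorem*}[Theorem \ref{thm.Sandwich}]
Let $X$ be a unibranch projective variety, $L$ a $\Q$-line bundle having an effective multiple, and $A$ an ample $\Q$-line bundle. Given $f\in C^0(X^{\an})$ and $\e>0$, there is a Fubini--Study function $\chi\le f+\e$ for $L+A$ which dominates every Fubini--Study function $\psi\le f$ for $L$.
\end{theorem*}

The case $f=0$ is a statement about base ideals $\fb(|\cdot|)$, in which a bar denotes integral closure.

\begin{cor*}[Corollary \ref{cor.BaseIdeals}]
For $X$, $L$ and $A$ as above, there is an $m>0$ such that
\[
\fb(|lL|)^m\subseteq\overline{\fb(|m(L+A)|)^{\,l}}
\]
for all $l>0$ for which $lL$ is a line bundle.
\end{cor*}

In particular, the non-nef locus of a divisor on a normal variety is its restricted base locus, as conjectured in \cite{BBP}. See \cite{ELMNP1,Mus,CDB,Sato} for the smooth, klt and strongly $F$-regular cases.

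The proof has two main ingredients. The first is the smooth case, where we follow \cite{BFJ,BJ,GJKM}. We apply multiplier and test ideals only on a product with $\PP^1$, so that no resolution is needed, and we reach singular varieties through de Jong's alterations \cite{dJ}. This gives what we want over a dense open set. The second ingredient handles the remaining strata. We project $X$ finitely onto $\PP^n$ and average a function over the $h$ sheets that come together along a stratum. The average can be approximated on $\PP^n$. Gluing the approximation back into $X$ multiplies the worst error along the stratum by $1-1/h$, so that error is zero. Induction on strata is also the method of \cite{FN}, and studying the largest gap between two regularizations is familiar from Ko\l odziej's continuity theorem \cite{Kol}. Finally, we pass from ample to arbitrary classes by adding the logarithm of a section, a device used for smooth varieties in \cite{BJadd}.

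\section{Psh functions, multiplier ideals and test ideals}

We recall the definitions of \cite{BJ} and prove the facts about them that we need. Varieties are integral and projective over $k$. An \emph{alteration} is a surjective generically finite morphism of varieties.

\subsection{Fubini--Study and psh functions}

A point $v$ of $X^{\an}$ consists of a scheme point of $X$, its \emph{support}, and a real valuation of the residue field that is trivial on $k$. For a section $s$ of a line bundle, put $\log|s|(v)=-v(s)\in[-\infty,0]$, computed in a trivialization at the center of $v$. These functions are continuous, and they define a compact Hausdorff topology. The group $\R_{>0}$ acts by scaling valuations. A surjective morphism induces a continuous surjection of these spaces, so semicontinuity can be checked after pullback. We write $\varphi^\star$ for the upper semicontinuous (usc) regularization of $\varphi$.

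Let $L$ be a $\Q$-line bundle. A \emph{monomial} of $L$ is a function $\frac1m\log|s|+\lambda$, where $0\ne s\in H^0(X,mL)$ and $\lambda\in\Q$. Its \emph{constant} $\lambda$ is its maximum, attained at the trivial valuation of $k(X)$. A \emph{Fubini--Study function} is the maximum of finitely many monomials. These functions form a set $\Hgf(L)$, and the finite-valued ones form $\cH(L)$. We have $\Hgf(L)+\Hgf(L')\subseteq\Hgf(L+L')$. If $A$ is ample, then $0\in\cH(A)$, and so $\Hgf(L)\subseteq\Hgf(L+A)$.

\begin{definition}[{\cite[Section 4]{BJ}}]
A function $\varphi\colon X^{\an}\to[-\infty,\infty)$, not identically $-\infty$, is \emph{$\theta$-psh} if it is the limit of a decreasing net $\varphi_i\in\Hgf(L_i)$ with $c_1(L_i)\to\theta$. The set of such functions is $\PSH(\theta)$.
\end{definition}

Psh functions are usc. They are preserved by sums, positive multiples and surjective pullbacks, with the corresponding operations on classes. The set $\PSH(\theta)$ is closed under finite maxima and addition of constants, and it grows when a nef class is added to $\theta$.

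We often use \emph{Dini's lemma}: if the infimum of a downward directed family of usc functions is strictly below a lower semicontinuous (lsc) function on a compact set, then so is some member of the family. For example, let $\varphi\in\PSH(\theta)$, let $L-\theta$ be ample, and let $f>\varphi$ be continuous. Then
\begin{equation}\label{eq.Dini}
\text{there is } \chi\in\Hgf(L)\text{ with }\varphi\le\chi<f.
\end{equation}

\begin{lemma}\label{lem.Criterion}
Let $\theta$ be nef, and let $\varphi\not\equiv-\infty$ be usc. Then $\varphi$ is $\theta$-psh if and only if, for every $L$ with $L-\theta$ ample and every continuous $f>\varphi$, there is $\chi\in\cH(L)$ with $\varphi<\chi<f$.
\end{lemma}

\begin{proof}
Such an $L$ is ample. If $\varphi$ is psh, take the function in \eqref{eq.Dini}, truncate it from below and add a small constant. Conversely, choose $L_j$ with $L_j-\theta$ ample and $c_1(L_j)\to\theta$. Order the pairs $(\chi,j)$ with $\varphi<\chi\in\cH(L_j)$ by decreasing $\chi$ and increasing $j$. By hypothesis they form a directed set, and the infimum of the $\chi$ is $\varphi$.
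\end{proof}

The \emph{envelope} of $f\in C^0(X^{\an})$ is the lsc function
\[
P_L(f)=\sup\{\psi\in\Hgf(L)\mid\psi\le f\}.
\]
If $M$ is ample, then $\inf f\le P_M(f)\le f$, and the supremum may be taken over $\cH(M)$. Dividing a competitor by $1+\e$ shows that, for rational $\e>0$,
\begin{equation}\label{eq.Scale}
P_{(1+\e)M}(f)\le(1+\e)P_M(f)\qquad\text{if } f\ge0.
\end{equation}

\subsection{Models}

Let $\varpi$ be the coordinate on $\A^1\subset\PP^1$. A point $v\in X^{\an}$ has a \emph{Gauss extension} $\hat v$ to $X\times\A^1$, given by $\hat v(\sum f_j\varpi^j)=\min_j(v(f_j)+j)$. We call $v$ \emph{divisorial} if $\hat v$ is a multiple of $\ord_E$ for a prime divisor $E$ over $X\times\A^1$. Divisorial points are supported at the generic point of $X$.

A \emph{flag ideal} is an ideal $\fa=\sum I_j\varpi^j$ on $X\times\A^1$, with $I_j\subseteq\cO_X$, that contains a power of $\varpi$. Suppose that $\psi=\max_j(\frac1m\log|s_j|+\lambda_j)\le0$ lies in $\cH(L)$ and that all $m\lambda_j$ are integers. Then the sections $s_j\varpi^{-m\lambda_j}$ generate a flag ideal $\fa$, and $\psi(v)=-\frac1m\hat v(\fa)$.

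A \emph{PL function} is a difference of two finite-valued Fubini--Study functions. PL functions are closed under maxima and minima, and they are dense in $C^0(X^{\an})$ \cite[Section 2]{BJ}. The next lemma is from \cite[Section 4]{BJ}.

\begin{lemma}\label{lem.Max}
For every PL function $f$ there is a finite set $\Sigma$ of divisorial points such that $\sup(\varphi-f)=\max_\Sigma(\varphi-f)$ for every psh function $\varphi$, of any class. Consequently, if $\varphi$ is psh, $g$ is usc, and $\varphi\le g$ at all divisorial points, then $\varphi\le g$.
\end{lemma}

\begin{proof}
Adding the same Fubini--Study function to $f$ and $\varphi$, we may assume that $f(v)=-\frac1m\hat v(\fa)$ for a flag ideal $\fa\subseteq(\varpi)$. Consider the components of the central fiber of the normalized blowup of $\fa$. They are $\mathbb G_m$-invariant, so their valuations, scaled to take the value $1$ on $\varpi$, are Gauss extensions. This defines $\Sigma$.

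It is enough to show that a monomial $\frac1m\log|s|+\lambda$ of $L$ which is at most $f$ on $\Sigma$ is at most $f$ everywhere. Here we use a common $m$ with $m\lambda$ an integer. On the normalized blowup, $s\varpi^{-m\lambda}$ is a rational section of the line bundle $\fa\cdot\cO(mL)$ without poles. It is therefore regular, which gives the inequality. For the last statement, note that $g$ is the infimum of the PL functions above it.
\end{proof}

\begin{lemma}[Gluing]\label{lem.Glue}
Let $M$ be ample, let $\psi,u\in\cH(M)$, and let $\Theta$ be a PL function such that $u<\psi$ on $\{\Theta=0\}$. Define $w=\max(u,\psi)$ on $\{\Theta\ge0\}$ and $w=\psi$ elsewhere. Then $w$ is a uniform limit of functions in $\cH(M)$.
\end{lemma}

\begin{proof}
By compactness, $w-\psi=\min\big((u-\psi)^+,\,j\Theta^+\big)$ for $j\gg0$, so $w$ is PL. Express $\psi$, $u$, $w$ and $|w-u|$ through finitely many flag ideals, and let $\cX$ be the blowup of $X\times\A^1$ along their product. Each of these functions $f$ then comes from a $\Q$-Cartier divisor $D_f$ supported on the central fiber. Precisely, $\nu(D_f)=f(\nu|_{k(X)})$ for every valuation $\nu$ of $k(X)(\varpi)$ over $k$ with $\nu(\varpi)=1$. The classes $M+D_\psi$ and $M+D_u$ are semiample.

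We claim that $M+D_w$ is nef on the central fiber. To check this we pass to the normalization. There the divisors $G=D_w-D_\psi$ and $G'=D_{|w-u|}$ are effective, and $-G'\le D_w-D_u\le G'$. Moreover $G$ and $G'$ have disjoint supports. Indeed, a valuation centered at a common point would give a point of $X^{\an}$ with $w>\psi$ and $w\ne u$. Now let $C$ be a curve in the central fiber. If $C\not\subseteq\Supp G$, then $(M+D_w)\cdot C\ge(M+D_\psi)\cdot C\ge0$. If $C\subseteq\Supp G$, then $(M+D_w)\cdot C=(M+D_u)\cdot C\ge0$. This proves the claim.

Since $\cX$ is the blowup of a flag ideal, there is a PL function $e$ with $M+D_e$ ample on $\cX$. For rational $0<\e<1$ put $w_\e=(1-\e)w+\e e$. Then $M+D_{w_\e}$ is ample on every fiber over $\A^1$, so some multiple of it is globally generated. Expanding generating sections in powers of $\varpi$ shows that $w_\e\in\cH(M)$.
\end{proof}

\subsection{Multiplier ideals and test ideals}

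Let $W$ be a smooth variety, $\fa\ne0$ an ideal and $t\in\Q_{>0}$. We write $\cJ(\fa^t)$ for the multiplier ideal in characteristic zero and for the test ideal in positive characteristic. We use three standard properties.
\begin{enumerate}
\item[(i)] $\fa^l\subseteq\cJ(\fa^l)\subseteq\cJ(\fa^{l/m})^m$ for all positive integers $l,m$.
\item[(ii)] $\ord_E\cJ(\fa^t)\ge t\ord_E(\fa)-A_W(E)$ for every prime divisor $E$ over $W$, where $A_W(E)$ is the log discrepancy.
\item[(iii)] Let $N,N',G$ be line bundles with $G$ very ample, $\fa\otimes N'$ globally generated, and $N\equiv tN'$. Then $\cJ(\fa^t)\otimes\cO(K_W+N+(\dim W+1)G)$ is globally generated.
\end{enumerate}
For characteristic zero, see \cite[Chapter 9]{Laz}. In positive characteristic, (i) is in \cite{HY,BMS}. Moreover, for a large power $q$ of the characteristic, $\cJ(\fa^t)\omega_W$ is the image of $\fa^{\lceil tq\rceil}\omega_W$ under the trace of the $q$-th power Frobenius $F$. The trace preserves forms that are regular along $E$, which gives (ii). The sheaf in (iii) is a quotient of a direct sum of copies of
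\[
F_*\cO\big(K_W+qN-\lceil tq\rceil N'+qG\big)\otimes\cO\big((\dim W)G\big).
\]
For large $q$ this is $0$-regular by Fujita vanishing, as in \cite[Section 4]{Mus}.

\begin{proposition}\label{prop.Smooth}
Let $Y$ be smooth, and let $\varphi$ be the supremum of a non-empty subset of $\cH(L)$ that is bounded above. There are an ample line bundle $H$ and, for all sufficiently divisible $l$, functions $\varphi_l\in\cH(L+\frac1lH)$ such that
\begin{enumerate}
\item[(a)] $\varphi^\star\le\varphi_l$;
\item[(b)] for every continuous $f\ge\varphi$ and every $\e>0$, we have $\varphi_l\le f+\e$ for large $l$.
\end{enumerate}
In particular $\varphi_l\to\varphi^\star$ pointwise, and $\varphi^\star$ is $L$-psh.
\end{proposition}

\begin{proof}
Note that $L$ is semiample. After taking maxima with a fixed member and subtracting a constant, we may assume that all members $\psi$ of the family satisfy $-C\le\psi\le0$ for an integer $C$. Monomials with constant below $-C$ can be discarded. Put $W=Y\times\PP^1$ and $N=L\boxtimes\cO(C)$. Then each member has the form $\psi(v)=-\frac1m\hat v(\fa)$ for an ideal $\fa$ on $W$ with $\fa\otimes\cO(mN)$ globally generated. Define
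\[
\fb_l=\sum_\psi\cJ(\fa^{l/m}),\qquad \varphi_l(v)=-\tfrac1l\,\hat v(\fb_l).
\]
By (iii), there are $H$ and $C'$, independent of $l$, such that $\fb_l$ is globally generated after twisting by $(lL+H)\boxtimes\cO(lC+C')$. Expanding sections in $\varpi$ gives $\varphi_l\in\Hgf(L+\frac1lH)$. By (i), $\varphi_l\ge\psi$ for all members $\psi$. So $\varphi_l$ is finite-valued and (a) holds. By (ii), $\varphi_l(v)\le\varphi(v)+O(1/l)$ at each divisorial point $v$. Now (b) follows by approximating $f$ by a PL function and applying Lemma~\ref{lem.Max}. The last statement follows from Lemma~\ref{lem.Criterion}.
\end{proof}

\begin{corollary}\label{cor.SmoothContinuous}
If $Y$ is smooth and $M$ is ample, then $P_M(f)$ is continuous for every $f\in C^0(Y^{\an})$.
\end{corollary}

\begin{proof}
We may assume $f\ge0$. Apply the proposition to $\varphi=P_M(f)$. By \eqref{eq.Scale}, we get $P_M(f)\le\varphi_l\le(1+\e)(P_M(f)+\e)$ for large $l$.
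\end{proof}

\section{Descent via finite covers}

In this section $X$ is an arbitrary variety of dimension $n$. We prove the last assertion of the Main Theorem, on which the other assertions will rest.

\begin{theorem}\label{thm.Descent}
Let $\theta\in N^1(X)_\R$ be nef and let $p\colon Y\to X$ be surjective. If $\varphi$ is a function on $X^{\an}$ such that $p^*\varphi$ is $p^*\theta$-psh, then $\varphi$ is $\theta$-psh.
\end{theorem}

We begin with a statement over a dense open set, which holds for all classes.

\begin{lemma}\label{lem.Generic}
For every alteration $p\colon Y\to X$ there is a dense open set $U\subseteq X$ with the following property. Let $\Phi\in\PSH(p^*\theta)$, let $L-\theta$ be ample, and let $f\in C^0(X^{\an})$ satisfy $\Phi<p^*f$. Then $\Phi\le p^*P_L(f)$ on $p^{-1}(U)^{\an}$.
\end{lemma}

\begin{proof}
Fix an ample line bundle $H$ on $Y$. Choose an ample line bundle $A$ on $X$ with non-zero sections $e\in H^0(Y,p^*A-H)$ and $c\in H^0(X,A)$, where $c$ lies in the conductor of the normalization $X^\nu\to X$. Let $U$ be the complement of $p(\{e=0\})\cup\{c=0\}$.

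Let $Y'$ be a normal model of a normal closure of $k(Y)/k(X)$, chosen so that the $k(X)$-embeddings of $k(Y)$ define morphisms $\sigma_j\colon Y'\to Y$. List each $\sigma_j$ with multiplicity equal to the inseparable degree. Let $N$ be a line bundle on $X$ and $s\in H^0(Y,p^*N)$. The $i$-th elementary symmetric function $a_i$ of the $\sigma_j^*s$ is a section of $iN$ on $X^\nu$, and
\begin{equation}\label{eq.Roots}
\max_i\tfrac1i\log|a_i|=\max_j\log|\sigma_j^*s|\qquad\text{on }Y'^{\an}.
\end{equation}

Let $\e>0$ be rational and so small that $L-2\e A-\theta$ is ample. By \eqref{eq.Dini} there is $\chi\in\Hgf(p^*(L-2\e A)+\e H)$ with $\Phi\le\chi<p^*f$. Then $\chi+\e\log|e|$ is a Fubini--Study function for $p^*(L-\e A)$, and it is at most $p^*f$. Given $y\in p^{-1}(U)^{\an}$ with $\Phi(y)>-\infty$, apply \eqref{eq.Roots} to a monomial which computes this function at $y$. We obtain a monomial $\psi\le f$ of $L-\e A$ on $X^\nu$ whose value at some point over $p(y)$ is at least $\Phi(y)+\e\log|e|(y)$. Since $c$ is in the conductor, $\psi+\e\log|c|$ is a monomial of $L$ on $X$. Therefore
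\[
P_L(f)(p(y))\ge\Phi(y)+\e\log|e|(y)+\e\log|c|(p(y)).
\]
Both logarithms are finite, and we let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Descent}]
Replacing $Y$ by a subvariety, we may assume that $p$ is an alteration. The function $\varphi$ is usc. We will prove the following statement.
\begin{itemize}
\item[$(*)$] Let $M$ be an ample $\Q$-line bundle, and let $\varphi$ be a bounded function such that $p^*\varphi$ is $p^*M$-psh. Then $\varphi\le P_M(f)$ for every continuous $f>\varphi$.
\end{itemize}
This suffices. Indeed, given $L$ and $f$ as in Lemma~\ref{lem.Criterion}, apply $(*)$ to $L$, $\max(\varphi,-C)$ and $f-2\e$, with $C$ large and $\e>0$ small and rational. By Dini's lemma, some $\psi\in\cH(L)$ with $\psi\le f-2\e$ satisfies $\varphi<\psi+\e$.

To prove $(*)$, we may add a constant and rescale, so we assume that $f\ge0$ and that $M$ is a very ample line bundle. Write $P=P_M(f)$.

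\smallskip\noindent\emph{Step 1: the case of smooth $X$.}
By Lemma~\ref{lem.Generic} and \eqref{eq.Scale}, for any $X$ we have $\varphi\le P$ on $U^{\an}$. If $X$ is smooth, then $P$ is continuous by Corollary~\ref{cor.SmoothContinuous}, and Lemma~\ref{lem.Max} gives $p^*\varphi\le p^*P$ everywhere. So the theorem holds for smooth $X$, and in particular for $\PP^n$.

\smallskip\noindent\emph{Step 2: the sheets along a stratum.}
Let $Z$ be the Zariski closure of the set of supports of the points where $\varphi>P$. We have seen that $Z\ne X$. Suppose that $Z\neq\emptyset$, and let $V$ be an irreducible component. Since $\dim V<n$, a general linear projection gives a finite surjective map
\[
\pi\colon X\to\PP^n,\qquad\pi^*\cO(1)=M,
\]
which is birational from $V$ onto $\pi(V)$. For some $a>0$, choose $g\in H^0(X,aM)$ that does not vanish on $V$ but vanishes on all other components of $Z$ and of $\pi^{-1}(\pi(V))$. Put
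\[
\ell=\tfrac1a\log|g|,\qquad d=\sup\{\varphi(x)-P(x)\mid x\in V^{\an},\ \ell(x)>-\infty\}.
\]
Then $0<d<\infty$ by the definition of $Z$.

Let $\rho\colon X'\to\PP^n$ be the normalization in a normal closure of $k(X)/k(\PP^n)$. Let $\sigma_1,\dots,\sigma_N\colon X'\to X$ be the distinct morphisms over $\PP^n$. The automorphism group $\Gamma$ of $X'$ over $\PP^n$ permutes the $\sigma_i$. It acts transitively on the fibers of $\rho$, both on scheme points and on $X'^{\an}$. It also acts transitively on the components $V'$ of $\rho^{-1}(\pi(V))$, all of which dominate $\pi(V)$. Hence the set
\[
S(V')=\{i\mid\sigma_i(V')=V\}
\]
has a cardinality $h\ge1$ that does not depend on $V'$. The maps $\sigma_i$ with $i\in S(V')$ agree on $V'$, because $V\to\pi(V)$ is birational. For every other $i$, the section $g$ vanishes on $\sigma_i(V')$. We conclude:
\begin{itemize}
\item[$(**)$] Let $x'\in X'^{\an}$ be such that $x=\sigma_1(x')$ lies in $V^{\an}$ and $\ell(x)>-\infty$. Then $\sigma_i(x')=x$ for exactly $h$ indices $i$, and $\ell(\sigma_i(x'))=-\infty$ for the others.
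\end{itemize}

\smallskip\noindent\emph{Step 3: averaging.}
Fix rational numbers $\tau,\eta,c,c'>0$ with
\[
\tau c>\sup(\varphi-P),\qquad \sup\varphi-\tau c'<\inf\varphi-\tau c.
\]
Put $\varphi_\tau=\varphi+\tau\max(\ell,-c')$. The function
\[
\frac1h\max_{|S|=h}\ \sum_{i\in S}\sigma_i^*\varphi_\tau
\]
on $X'^{\an}$ is $\Gamma$-invariant, so it equals $\rho^*\Psi$ for a bounded function $\Psi$ on $(\PP^n)^{\an}$. Take an alteration of $X'$ on which every $\sigma_i$ factors through $Y$. There the pullback of $\Psi$ is psh for the pullback of $(1+\tau)\cO(1)$. By Step 1, $\Psi$ itself is psh. Thus $\pi^*\Psi$ is $(1+\tau)M$-psh on $X$.

Let $K=V^{\an}\cap\{\ell\ge-c\}$. By $(**)$ and the choice of $c'$,
\begin{equation}\label{eq.OnV}
\pi^*\Psi=\varphi+\tau\ell\qquad\text{on }K.
\end{equation}
We now bound $\pi^*\Psi$ near $K$, working inside the compact set $\{\sigma_1^*\ell\ge-c\}$. At a point $x'\in\sigma_1^{-1}(K)$ we have, for every $i$,
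\[
\sigma_i^*\varphi_\tau<\sigma_1^*(P+d+\tau\ell)+\eta .
\]
The left side is usc and the right side is lsc, so these inequalities persist near $x'$. For the $N-h$ indices with $\ell(\sigma_i(x'))=-\infty$, we also have $\sigma_i^*\varphi_\tau<\sigma_1^*\varphi_\tau$ near $x'$, by the choice of $c'$. So near $x'$ the maximum defining $\Psi$ is attained by a set $S$ containing $1$. We keep the term $i=1$ and apply the inequality above to the other $h-1$ terms.

Let $\iota$ be the maximum of $\log|t|$ over finitely many sections $t$ that cut out $V$. The compact sets $T=\{\ell\ge-c,\ \iota\le-r\}$ shrink to $K$ as $r\to\infty$. So for a large integer $r$ we obtain
\begin{equation}\label{eq.Tube}
u_0:=\pi^*\Psi-\frac{h-1}{h}\,d-\eta\ <\ \frac1h\,\varphi+\frac{h-1}{h}\,P+\tau\ell\qquad\text{on }T.
\end{equation}

\smallskip\noindent\emph{Step 4: gluing.}
We have $T=\{\Theta\ge0\}$ for the PL function
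\[
\Theta=\min\big(\max(\ell,-2c)+c,\ -\max(\iota,-2r)-r\big).
\]
By \eqref{eq.Tube}, $u_0<f$ on $T$. We claim that $u_0<P$ on $\{\Theta=0\}$. At a point of $T$ with $\ell=-c$, this follows from $\tau c>\sup(\varphi-P)$. A point of $T$ with $\iota=-r$ is supported neither in $V$ nor in $\{g=0\}$, hence outside $Z$. There $\varphi\le P$, and the claim again follows from \eqref{eq.Tube}.

By Dini's lemma there is $\psi\in\cH(M)$ with $\psi\le f$ everywhere and $u_0<\psi$ on $\{\Theta=0\}$. Since $u_0$ is $(1+\tau)M$-psh, Lemma~\ref{lem.Criterion} and Dini's lemma give $u\in\cH((1+2\tau)M)$ with
\[
u>u_0\ \text{ everywhere},\qquad u<f\ \text{ on }T,\qquad u<\psi\ \text{ on }\{\Theta=0\}.
\]
The function $w$ of Lemma~\ref{lem.Glue} is then at most $f$. Hence $w\le(1+2\tau)P$ by \eqref{eq.Scale}. On $K$ we have $w\ge u_0$, so \eqref{eq.OnV} yields
\[
(1+2\tau)P\ \ge\ \varphi+\tau\ell-\frac{h-1}{h}\,d-\eta\qquad\text{on }V^{\an}\cap\{\ell\ge-c\}.
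\]
Let $c\to\infty$, and then let $\tau,\eta\to0$. We get $d\le\frac{h-1}{h}d$, which contradicts $d>0$. Thus $Z=\emptyset$ and $(*)$ holds.
\end{proof}

\section{Envelopes in ample classes via alterations}

We now bring in the unibranch hypothesis. It guarantees that usc regularization commutes with pullback to an alteration, so that Theorem~\ref{thm.Descent} applies to envelopes. We need a Bernstein inequality on curves.

\begin{lemma}\label{lem.Bernstein}
Let $\Omega$ be an algebraically closed field with a non-trivial non-Archimedean absolute value. Let $C$ be a smooth connected projective curve over $\Omega$, and let $H$ be a line bundle with a continuous metric on $C(\Omega)$. Given $a,b\in C(\Omega)$ and a neighborhood $B$ of $b$, there is a constant $\kappa$ such that
\[
\log|s|(a)\le\sup_B\log|s|+\kappa r\qquad\text{for all } r>0\text{ and } s\in H^0(C,rH).
\]
\end{lemma}

\begin{proof}
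We may assume $a\ne b$. By Riemann--Roch there is a finite map $z\colon C\to\PP^1$ whose only zero is $b$, with $z(a)\ne\infty$. By continuity of roots, the sets $\{|z|\le\delta\}$ with $\delta\in|\Omega^\times|$ form a neighborhood basis of $b$. Let $D=z^*(\infty)$. For some $j>0$ choose a section $e$ of $jD-H$ that vanishes at neither $a$ nor $b$. Regard $F=se^r$ as a rational function. There are $\delta$ and $\gamma>0$, independent of $r$ and $s$, such that $|s|(a)\le\gamma^r|F(a)|$ and $|F|\le\gamma^r\sup_B|s|$ on $\{|z|\le\delta\}$.

The $i$-th coefficient $c_i$ of the characteristic polynomial of $F$ over $\Omega(z)$ is a polynomial of degree at most $ijr$. On the disc of radius $\delta$ it is bounded by $(\gamma^r\sup_B|s|)^i$. Hence
\[
|F(a)|\le\max_i|c_i(z(a))|^{1/i}\le\max\big(1,|z(a)|/\delta\big)^{jr}\,\gamma^r\sup_B|s|.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm.Ample}
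Let $X$ be unibranch and let $M$ be ample. Then $P_M(f)$ is continuous for every $f\in C^0(X^{\an})$. Hence, for every $\e>0$, there is $\chi\in\cH(M)$ with $P_M(f)\le\chi\le f+\e$.
\end{theorem}

\begin{proof}
Put $P=P_M(f)$. By \cite[Theorem 4.1]{dJ} there is an alteration $p\colon Y\to X$ with $Y$ smooth and projective. Let $Y\xrightarrow{q}X'\xrightarrow{\rho}X$ be its Stein factorization. By Proposition~\ref{prop.Smooth}, the function $\Phi=(p^*P)^\star$ is $p^*M$-psh, and it is the limit of functions $\varphi_l\in\cH(p^*M+\frac1lH)$. We show that $\Phi=p^*(P^\star)$.

First, $\Phi$ is constant on the fibers of $Y^{\an}\to X'^{\an}$. Two points of a fiber are induced by points $a,b\in Y(\Omega)$ with the same image in $X'(\Omega)$, for some field $\Omega\supseteq k$ as in Lemma~\ref{lem.Bernstein}. The geometric fibers of $q$ are connected. So we may assume that $a$ and $b$ come from a smooth connected curve $C$ over $\Omega$ that is contracted by $q$. On $C$ the bundle $p^*M$ is trivial, together with its metric. Fix $l$ and $\e>0$, and choose a neighborhood $B$ of $b$ on which $\varphi_l\le\varphi_l(b)+\e$. Apply Lemma~\ref{lem.Bernstein} to the monomials of $\varphi_{l'}$, and then Proposition~\ref{prop.Smooth}(b) to the continuous function $\varphi_l$. For large $l'$ this gives
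\[
\Phi(a)\le\varphi_{l'}(a)\le\sup_B\varphi_{l'}+\kappa/l'\le\varphi_l(b)+2\e+\kappa/l'.
\]
Thus $\Phi(a)\le\Phi(b)$, and equality holds by symmetry. So $\Phi$ descends to a usc function on $X'^{\an}$, which must be $(\rho^*P)^\star$.

Next, $(\rho^*P)^\star=\rho^*(P^\star)$. The inequality $\le$ is clear. To prove $\ge$ we may replace $X'$ by a finite cover, so we assume that $X'$ is the normalization of $X$ in a normal extension of $k(X)$. Since $X$ is unibranch, $X^\nu\to X$ is a universal homeomorphism. Therefore the automorphisms of $X'$ over $X$ act transitively on the fibers of $X'^{\an}\to X^{\an}$. The function $(\rho^*P)^\star$ is invariant, so it is the pullback of a usc function that is at least $P$. This proves $\ge$.

Now $p^*(P^\star)=\Phi$ is psh, and $P^\star\le f$. Statement $(*)$ in the proof of Theorem~\ref{thm.Descent} gives $P^\star\le P_M(f+\e)=P+\e$ for all rational $\e>0$. So $P$ is continuous. The last assertion follows from Dini's lemma.
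\end{proof}

\section{Envelopes in arbitrary classes}

Throughout this section $X$ is unibranch.

\begin{theorem}\label{thm.Sandwich}
Let $L$ be a $\Q$-line bundle having an effective multiple, and let $A$ be an ample $\Q$-line bundle. For every $f\in C^0(X^{\an})$ and $\e>0$, there is $\chi\in\Hgf(L+A)$ with
\[
P_L(f)\le\chi\le f+\e.
\]
\end{theorem}

Fix a very ample line bundle $B$ such that $M=L+B$ is ample. We first treat the region where the envelope is not too negative. The scaling action will then take care of the poles.

\begin{lemma}\label{lem.Truncated}
Let $f\le0$ be continuous, and let $\mu>0$ and $0<\e<1$ be rational. There is $\chi\in\Hgf(L+\e B)$ with $\chi\le f+\e$ and $P_L(f)\le\max(\chi,-\mu)$.
\end{lemma}

\begin{proof}
Let $b$ be a non-zero section of $B$ and put $\ell=\log|b|$. Choose a rational number $R$ so large that
\[
\mu+\e\le\tfrac{\e}{2}R\qquad\text{and}\qquad \e-\tfrac{\e}{2}(R+\inf f)\le\inf f.
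\]
The function $F=\max(f+\ell,-R)$ is continuous. By Theorem~\ref{thm.Ample} there is $\chi_b\in\cH(M)$ with $P_M(F)\le\chi_b\le F+\e$. In particular $P_L(f)+\ell\le\chi_b$.

Consider a monomial $\frac1m\log|s|+\lambda$ of $\chi_b$ with $\lambda\ge-\mu$, where $m$ is sufficiently divisible. We have $\lambda\le\e$ and
\[
\tfrac1m\log|s|\le\max(\ell,-R)+\mu+\e .
\]
A valuation of $k(X)$ at which $\ell<0$ can be scaled so that $\ell=-R$. It follows that $\frac1m\log|s|\le(1-\frac\e2)\ell$ at every valuation of $k(X)$. Therefore $t=s/b^{m(1-\e/2)}$ is regular on $X^\nu$. It is also regular on $X$ away from $\{b=0\}$. Locally, $\cO_X[t]/\cO_X$ is thus a coherent module killed by a power of $b$. So $(tb^{m\e/2})^j$ is regular on $X$ for large $j$, and
\[
\psi=\tfrac1m\log|t|+\tfrac\e2\,\ell+\lambda
\]
is a monomial of $L+\e B$ on $X$. It agrees with the original monomial on $\{\ell=0\}$.

We check that $\psi\le f+\e$. Where $f+\ell\ge-R$, we have $\psi\le f+\ell+\e-(1-\e)\ell\le f+\e$. Elsewhere $\ell<-R-\inf f$, and then $\psi\le\e+\frac\e2\ell\le\inf f$.

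Now let $b$ run through a basis of $H^0(X,B)$. Let $\chi$ be the maximum of all the resulting monomials $\psi$, together with one monomial of $L$ that is at most $f$. Suppose that $P_L(f)(v)>-\mu$. Some basis element $b$ does not vanish at the center of $v$, and then $\ell(v)=0$ and $\chi_b(v)\ge P_L(f)(v)$. A monomial that computes $\chi_b(v)$ has constant at least $-\mu$. Hence $\chi(v)\ge P_L(f)(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Sandwich}]
We may assume that $f\le0$ and that $\e$ is small and rational. Apply Lemma~\ref{lem.Truncated} to the zero function with $\mu=2$, and call the result $\chi_0$. Its constants are at most $\e$. Replacing them by $0$ gives a function $\chi_1\in\Hgf(L+\e B)$ that is homogeneous under scaling and satisfies $\chi_0-\e\le\chi_1\le0$. We claim that
\begin{equation}\label{eq.Homogeneous}
(1+\e)\tfrac1m\log|s|\le\chi_1\qquad\text{for all } 0\ne s\in H^0(X,mL).
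\end{equation}
If $0<v(s)<\infty$, scale $v$ so that $v(s)=m$. Then $\chi_0(v)\ge-1$, so $\chi_1(v)\ge-1-\e$. If $v(s)=0$, then $\chi_1\ge-\e$ at all multiples of $v$, so $\chi_1(v)=0$. If $v(s)=\infty$ there is nothing to prove.

Since $f\le0$, it follows from \eqref{eq.Homogeneous} that $(1+\e)P_L(f)\le\chi_1$. Choose a rational $\mu>0$ with $-\e\mu\le\inf f$, and let $\chi_2$ be given by Lemma~\ref{lem.Truncated} for $f$, $\mu$ and $\e$. Put
\[
\chi=\max\Big(\chi_2,\ \frac{1-\e}{1+\e}\,\chi_1-\e\mu\Big).
\]
Then $\chi\le f+\e$. Where $P_L(f)>-\mu$, we have $P_L(f)\le\chi_2$. Elsewhere,
\[
P_L(f)\le(1-\e)P_L(f)-\e\mu\le\frac{1-\e}{1+\e}\,\chi_1-\e\mu.
\]
Finally, both $L+\e B$ and $\frac{1-\e}{1+\e}(L+\e B)$ tend to $L$ as $\e\to0$. So $\chi\in\Hgf(L+A)$ for small $\e$.
\end{proof}

This gives a replacement for Lemma~\ref{lem.Criterion} that does not require nefness.

\begin{corollary}\label{cor.Criterion}
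Let $\theta\in N^1(X)_\R$, and let $\varphi\not\equiv-\infty$ be usc. Suppose that $\varphi\le P_L(f)^\star$ for every $L$ with $L-\theta$ ample and every continuous $f>\varphi$. Then $\varphi$ is $\theta$-psh.
\end{corollary}

\begin{proof}
Choose $L_j$ with $c_1(L_j)\to\theta$ and all $L_j-L_{j+1}$ ample. By hypothesis each $L_j$ has an effective multiple. Let $I$ be the set of pairs $(\chi,j)$ such that $\chi\in\Hgf(L_j)$ and $\chi\ge P_{L_{j'}}(f')$ for some $j'$ and some continuous $f'>\varphi$. Order $I$ by decreasing $\chi$ and increasing $j$. Every such $\chi$ is usc, so $\chi\ge\varphi$.

Let $j$ and a continuous $f>\varphi$ be given, and choose $\e>0$ with $f-\e>\varphi$. Theorem~\ref{thm.Sandwich}, applied to $L_{j+1}$, $L_j-L_{j+1}$ and $f-\e$, gives a pair $(\chi,j)\in I$ with $\chi\le f$. It then satisfies $\chi\le P_{L_j}(f)$. Since $P_{L_j}(f)$ decreases when $j$ increases or $f$ decreases, $I$ is directed. The infimum of the net is $\varphi$.
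\end{proof}

\begin{theorem}\label{thm.Envelope}
Every class $\theta\in N^1(X)_\R$ has the envelope property.
\end{theorem}

\begin{proof}
Let $\varphi=(\sup_\alpha\varphi_\alpha)^\star$ for a non-empty family in $\PSH(\theta)$ that is bounded above. If $L-\theta$ is ample and $f>\varphi$ is continuous, then $\varphi_\alpha\le P_L(f)$ for all $\alpha$ by \eqref{eq.Dini}. So $\varphi\le P_L(f)^\star$, and Corollary~\ref{cor.Criterion} applies.
\end{proof}

\section{Transformation rules and base loci}

We continue to assume that $X$ is unibranch. Given an alteration $p\colon Y\to X$ and a usc function $\Phi$ on $Y^{\an}$, let $p_*\Phi(x)$ be the maximum of $\Phi$ on the fiber over $x$. This function is usc by compactness.

\begin{theorem}\label{thm.Pushforward}
If $p\colon Y\to X$ is an alteration and $\Phi\in\PSH(p^*\theta)$, then $p_*\Phi\in\PSH(\theta)$.
\end{theorem}

\begin{proof}
Let $L-\theta$ be ample and let $f>p_*\Phi$ be continuous. By Lemma~\ref{lem.Generic}, we have $\Phi\le p^*(P_L(f)^\star)$ at all divisorial points. By Lemma~\ref{lem.Max} this holds everywhere. Now apply Corollary~\ref{cor.Criterion}.
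\end{proof}

The next corollary completes the proof of the Main Theorem.

\begin{corollary}\label{cor.Pullback}
Let $p\colon Y\to X$ be surjective and let $\theta\in N^1(X)_\R$. A function $\varphi$ on $X^{\an}$ is $\theta$-psh if and only if $p^*\varphi$ is $p^*\theta$-psh. If $p$ is birational, then $p^*\colon\PSH(\theta)\to\PSH(p^*\theta)$ is bijective.
\end{corollary}

\begin{proof}
If $p^*\varphi$ is psh, restrict it to a subvariety of $Y$ that is an alteration of $X$, and use $p_*p^*\varphi=\varphi$. If $p$ is birational and $\Phi\in\PSH(p^*\theta)$, then the psh functions $p^*p_*\Phi$ and $\Phi$ agree at divisorial points. They are equal by Lemma~\ref{lem.Max}.
\end{proof}

We turn to linear series. For a valuation $v$ of $k(X)$, put $v(\|L\|)=\inf_l\frac1lv(\fb(|lL|))$. Let $\theta$ be pseudoeffective, and let $L$ range over the $\Q$-line bundles with $L-\theta$ ample. The \emph{restricted base locus} $\mathbf B_-(\theta)$ is the union of the stable base loci of these $L$. The \emph{non-nef locus} of $\theta$ is the union of the centers of the divisorial valuations $v$ of $k(X)$ with $\sup_Lv(\|L\|)>0$.

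\begin{corollary}\label{cor.BaseIdeals}
Let $L$ be a $\Q$-line bundle having an effective multiple, and let $A$ be ample. There is an $m>0$ such that
\[
\fb(|lL|)^m\subseteq\overline{\fb(|m(L+A)|)^{\,l}}
\]
whenever $lL$ is a line bundle. Consequently, the non-nef locus of a pseudoeffective class $\theta$ equals $\mathbf B_-(\theta)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm.Sandwich} with $f=0$ and $\e=1$, and write $\chi$ in terms of sections of a single multiple $m(L+A)$. For every valuation $v$ of $k(X)$ we get
\[
\tfrac1m\,v\big(\fb(|m(L+A)|)\big)\le\tfrac1l\,v\big(\fb(|lL|)\big)+1.
\]
Scaling $v$ removes the constant. The containment follows from the valuative criterion for integral closure.

The non-nef locus is contained in $\mathbf B_-(\theta)$ by definition. Conversely, let $x$ be a closed point of the stable base locus of $L'$, where $L'-\theta$ is ample. Write $L'=L+A$ with $A$ and $L-\theta$ ample, and let $v$ be a divisorial valuation centered at $x$. Then $v(\|L\|)\ge\frac1mv(\fb(|mL'|))>0$.
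\end{proof}

\section{Further questions}

Our arguments are qualitative, and they leave some natural refinements open.

\begin{question}[Effectivity]
Fix $X$ and an ample line bundle $H$. Can one take $m=O(j)$ in Corollary~\ref{cor.BaseIdeals} when $L$ is a line bundle and $A=\frac1jH$?
\end{question}

For smooth $X$ the answer is yes, by properties (i) and (iii) of multiplier and test ideals. The averaging in Section 3 loses a fixed factor at each step and gives no such bound.

\begin{question}[Restricted volumes]
Let $X$ be normal, let $A$ be ample, and let $V$ be an irreducible component of the augmented base locus of $L$. Does the restricted volume of $L+\e A$ along $V$ tend to zero with $\e$?
\end{question}

This holds for smooth complex varieties \cite{ELMNP2}, and the restricted volume of $L$ itself is zero on any normal variety \cite{BCL}.

\begin{question}[Other ground fields]
Does the Main Theorem hold for all classes over an arbitrary complete non-Archimedean field?
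\end{question}

\begin{thebibliography}{ELMNP09}

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008), 43--61.

\bibitem[BBP13]{BBP} S.~Boucksom, A.~Broustet and G.~Pacienza, \emph{Uniruledness of stable base loci of adjoint linear systems via Mori theory}, Math. Z. \textbf{275} (2013), 499--507.

\bibitem[BCL14]{BCL} S.~Boucksom, S.~Cacciola and A.~F.~Lopez, \emph{Augmented base loci and restricted volumes on normal varieties}, Math. Z. \textbf{278} (2014), 979--985.

\bibitem[BFJ16]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. \textbf{25} (2016), 77--139.

\bibitem[BJ22a]{BJ} S.~Boucksom and M.~Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{31} (2022), 647--836.

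\bibitem[BJ22b]{BJadd} S.~Boucksom and M.~Jonsson, \emph{Addendum to the article `Global pluripotential theory over a trivially valued field'}, arXiv:2206.07183.

\bibitem[CD13]{CDB} S.~Cacciola and L.~Di~Biagio, \emph{Asymptotic base loci on singular varieties}, Math. Z. \textbf{275} (2013), 151--166.

\bibitem[dJ96]{dJ} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Dem85]{Dem} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

\bibitem[ELMNP06]{ELMNP1} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye and M.~Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier \textbf{56} (2006), 1701--1734.

\bibitem[ELMNP09]{ELMNP2} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye and M.~Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. \textbf{131} (2009), 607--651.

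\bibitem[FGK22]{FGK} Y.~Fang, W.~Gubler and K.~K\"unnemann, \emph{On the non-archimedean Monge--Amp\`ere equation in mixed characteristic}, arXiv:2203.12282.

\bibitem[FN80]{FN} J.~E.~Forn\ae ss and R.~Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. \textbf{248} (1980), 47--72.

\bibitem[GJKM19]{GJKM} W.~Gubler, P.~Jell, K.~K\"unnemann and F.~Martin, \emph{Continuity of plurisubharmonic envelopes in non-archimedean geometry and test ideals}, Ann. Inst. Fourier \textbf{69} (2019), 2331--2376.

\bibitem[HY03]{HY} N.~Hara and K.-i.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3143--3174.

\bibitem[Ko\l98]{Kol} S.~Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, Berlin, 2004.

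\bibitem[Mus13]{Mus} M.~Musta\c{t}\u{a}, \emph{The non-nef locus in positive characteristic}, A celebration of algebraic geometry, Clay Math. Proc. \textbf{18} (2013), 535--551.

\bibitem[Sat18]{Sato} K.~Sato, \emph{Stability of test ideals of divisors with small multiplicity}, Math. Z. \textbf{288} (2018), 783--802.

\end{thebibliography}

\end{document}
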